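# Periodic points in Bowen balls and the periodic pressure of every rational map

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every rational map of degree at least two, a Bowen ball of length $n$ and small radius $r$, centred in the Julia set, contains at most $Cn^{10}\exp(Cn/\log(1/r))$ points of period $n$. This proves Hypothesis H of Przytycki, Rivera-Letelier and Smirnov, and the stronger hypothesis of Binder, Makarov and Smirnov, for all rational maps. Consequently periodic points compute the geometric pressure at every real parameter. We also show that at most $2d-2$ cycles of period $np$ come within distance $c/n$ of a Cremer point of period $p$.

## 1. Introduction

Let $f$ be a rational map of degree $d\ge2$ with Julia set $J$. Distances $\sigma$, balls $B(x,r)$ and derivative norms $|Df|$ refer to the spherical metric $|dz|/(1+|z|^2)$. Put
$$B_n(x,r)=\{y:\sigma(f^jx,f^jy)<r\text{ for }0\le j<n\}.$$
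For real $t$ let
$$P(t)=\sup_\mu\Big(h_\mu(f)-t\int\log|Df|\,d\mu\Big),\qquad Z_n(t)=\sum_{x\in \operatorname{Fix}(f^n)\cap J}|Df^n(x)|^{-t},$$
where $\mu$ ranges over invariant probability measures on $J$. The function $P$ is the *geometric pressure*, and $\limsup\frac1n\log Z_n(t)$ is the *periodic pressure*.

### Previous results

Two hypotheses on points of exact period $n$ in $J$ have been used to compare these pressures.

* **H.** For every $\delta>0$ and all large $n$, a set of such points whose orbits stay pairwise $e^{-\delta n}$-close has at most $e^{\delta n}$ elements.
* **BMS.** For every $\varepsilon>0$ there is $r>0$ such that, for all large $n$ and every such point $x$, the set $B_n(x,r)$ contains at most $e^{\varepsilon n}$ such points.

Clearly BMS implies H. Binder, Makarov and Smirnov [BMS] proved BMS for polynomials without indifferent cycles, and asked whether that assumption can be removed. Przytycki, Rivera-Letelier and Smirnov [PRS] proved that H implies equality of the two pressures for $t\ge0$. H holds under weak hyperbolicity assumptions; the general question is raised in [P2].

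The best previous result allowing Cremer points that I know of is Przytycki's [P3]. It gives H, and hence equality for $t\ge0$, for quadratic and other unicritical polynomials. For quadratic polynomials it also shows that at most one cycle of period $np$ stays within $r_0e^{-\delta n}$ of a Cremer cycle of period $p$ (for $p>1$ this uses a remark of Petersen). The proof uses external rays. General polynomials and rational maps are left open there, as is BMS for quadratic polynomials.

### New results

In Theorems A and B, $f$ is an arbitrary rational map of degree $d\ge2$.

**Theorem A.** *There are $C,r_0>0$ such that for all $x\in J$, $n\ge1$ and $0<r\le r_0$,*
$$\#\big(\operatorname{Fix}(f^n)\cap B_n(x,r)\big)\le C\,n^{10}\exp\frac{Cn}{\log(1/r)}.$$
*In particular, BMS and H hold for every rational map.*

For $r=e^{-\delta n}$ the bound is polynomial in $n$. The order $n/\log(1/r)$ in the exponential is optimal (§4). The power $10$ is not optimized, and I do not recover the linear bound stated in [P3] for exponentially small bunches of quadratic polynomials.

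**Theorem B.** *There is $C$ such that for all $t\in\mathbb R$ and $n\ge2$,*
$$Z_n(t)\le 2^{|t|}\exp\big(nP(t)+C\sqrt n\log n\big).\tag{1}$$
*The periodic pressure equals $P(t)$ for every real $t$. For $t\ge0$, the sequence $\frac1n\log Z_n(t)$ converges to $P(t)$.*

**Theorem C.** *Let $z_0$ be a Cremer point of period $p$ of a rational map $f$ of degree $d\ge2$. If $f$ is a polynomial, let $K\le d-1$ be its number of distinct finite critical values; otherwise let $K=2d-2$. There is $c>0$ such that, for every $n\ge2$, at most $K$ cycles of exact period $np$ meet $B(z_0,c/n)$.*

For quadratic polynomials $K=1$, so even there Theorem C improves the radius from $r_0e^{-\delta n}$ to $c/n$. The bound $d-1$ is attained in every degree (§6).

### Method and background

Fatou bounded the number of indifferent cycles by perturbing the map until many became attracting. We make this idea quantitative. If $f^n-\mathrm{id}$ has very many zeros in a disc, then it is extremely small, and near a suitable point it resembles an exponential. A perturbation of $f$ of degree at most $dn$ then has too many attracting cycles.

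Besides standard complex analysis and ergodic theory, we use the following results.

* **(F)** Every attracting cycle of a rational or polynomial-like map of degree $D\ge2$ attracts a critical value. A rational map of degree $D$ thus has at most $2D-2$ attracting cycles. It has finitely many non-repelling cycles. See [M], [DH].
* **(P)** For real $t$, $P(t)$ is the supremum of the topological pressures $P(f|_X,-t\log|Df|)$ over expanding repellers $X\subset J$. For $t>0$ see [PRS]. For $t\le0$ only measures with positive exponent matter, by Ruelle's inequality, and this is Katok's approximation theorem [PU, §11.6].
* **(L)** The multiplier of an irrationally indifferent cycle has nonzero differential on the space of rational maps of degree $d$ (Levin [L]).

Fact (P) is used only for the lower bound in Theorem B, and (L) only for Theorem C. The letters $C,c$ denote positive constants that may change from line to line. They are absolute in §2 and may depend on $f$ afterwards.

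## 2. Many fixed points force many attracting ones

Write $\mathbb D_a=\{|z|<a\}$ and $\|u\|_a=\sup_{\mathbb D_a}|u|$. If $u$ is holomorphic on $\mathbb D_b$ and has $N$ zeros in $\overline{\mathbb D}_a$, where $a<b$, then division by a Blaschke product gives
$$\|u\|_a\le\Big(\frac{2ab}{a^2+b^2}\Big)^N\|u\|_b.\tag{2}$$

**Lemma 1.** *Let $M\ge1$, and let $u$ be holomorphic on $\mathbb D_{10}$ with $\|u\|_{10}\le e^M$ and $\|u\|_1\ge e^{-M}$.*

*(a) The mean of $\log|u|$ on the unit circle is at least $-CM$.*

*(b) For some $R\in[4,5]$ we have $|u|\ge e^{-CM^2}$ and $|u'/u|\le CM^2$ on the annulus $R-c/M\le|z|\le R$.*

*Proof.* Let $a_1,\dots,a_m$ be the zeros of $u$ in $\overline{\mathbb D}_8$. By (2), $m\le CM$. Write $u=v\prod(z-a_i)$. The maximum principle gives $\|v\|_9\le e^M$, and $\|v\|_1\ge9^{-m}e^{-M}$. Harnack's inequality for $M-\log|v|$ on $\mathbb D_8$ then gives $|\log|v||+|v'/v|\le CM$ on $\mathbb D_7$.

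Part (a) follows because each $\log|z-a_i|$ has nonnegative mean on the unit circle. For (b), take an open interval of length $1/(m+1)$ in $[4,5]$ containing no $|a_i|$. When $|z|$ lies in its middle third, $|z-a_i|\ge1/(3m+3)$ for all $i$. ∎

The next lemma is a form of the Wiman–Valiron principle; see [H].

**Lemma 2.** *Let $K\ge1$ be an integer, $T=11K$ and $k=10^4T^2$. Let $u\not\equiv0$ be holomorphic near $\overline{\mathbb D}_R$, and let $z_0$ maximize $|u(z)|(R-|z|)^k$ on $\overline{\mathbb D}_R$. Suppose $|z_0|\ge R/2$, and put*
$$\nu=\frac{k}{R-|z_0|}\,\frac{|z_0|}{z_0},\qquad \Delta=\{|z-z_0|\le T/|\nu|\}.$$
*Then $u'(z_0)=\nu u(z_0)$. Moreover, let $|b|=|u(z_0)|$, and let $w$ be holomorphic near $\Delta$ with $|w|\le|b|/250$ on $\Delta$. Then $u+w-b$ has $K+1$ distinct zeros in $\Delta$ at which*
$$\Big|\frac{(u+w)'}{b\nu}-1\Big|<\frac15.$$

*Proof.* For $|\zeta|\le2T$ put $z=z_0+\zeta/\nu$ and $\xi=(|z|-|z_0|)/(R-|z_0|)$. Then $|\xi|\le|\zeta|/k\le\frac12$. Since $R-|z_0|\le|z_0|$, we also have
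$$\xi\le \frac{\operatorname{Re}\zeta}{k}+\frac{|\zeta|^2}{2k^2}.$$
By maximality and the inequality $-\log(1-\xi)\le\xi+\xi^2$,
$$|u(z)/u(z_0)|\le(1-\xi)^{-k}\le\exp\big(\operatorname{Re}\zeta+3|\zeta|^2/(2k)\big).$$
Thus $H(\zeta)=e^{-\zeta}u(z)/u(z_0)$ satisfies $H(0)=1$ and $|H(\zeta)|\le e^{3|\zeta|^2/(2k)}$. This forces $H'(0)=0$, which is the first claim. By the Borel–Carathéodory inequality,
$$|H-1|\le2(e^{6T^2/k}-1)<0.002\quad\text{for }|\zeta|\le T.$$

Write $b=e^{i\theta}u(z_0)$ with $|\theta|\le\pi$, and let $\zeta_m=i\theta+2\pi im$ for $0\le m\le K$. The discs $|\zeta-\zeta_m|\le1$ are disjoint and lie in $|\zeta|\le T$. On each of them, $\Phi(\zeta)=(u+w-b)(z)/b$ differs from $e^{\zeta-\zeta_m}-1$ by less than $0.01$. By Rouché's theorem, $\Phi$ has a zero within $0.1$ of $\zeta_m$. Cauchy's estimate gives $|\Phi'-1|<1/5$ there. ∎

**Proposition 3.** *Let $M\ge1$ and let $K\ge1$ be an integer. Let $G(z,t)$ be holomorphic on $\mathbb D_{10}\times\mathbb D_1$ with $|G|\le e^M$. Put $E=G(\cdot,0)$ and $V=\partial_tG(\cdot,0)$. Assume that $E\not\equiv0$, that $\|V\|_1\ge e^{-M}$, and that for each $t$ the map $z\mapsto z+G(z,t)$ has at most $K$ attracting fixed points. Then $E$ has at most $CKM(K+M)$ zeros in $\overline{\mathbb D}_1$.*

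*Proof.* Suppose the number of zeros is $N\ge AKM(K+M)$, where $A$ is a sufficiently large absolute constant. Take $R$ from Lemma 1(b) applied to $V$, and take $T,k$ as in Lemma 2. Let $z_0$ maximize $|E(z)|(R-|z|)^k$ on $\overline{\mathbb D}_R$.

*Locating $z_0$.* The function $m(s)=\log\|E\|_s$ is increasing and convex in $\log s$. By (2), $m(2)-m(1)\ge N\log(5/4)$. Hence
$$m(s')-m(s)\ge N(s'-s)/20\qquad(2\le s\le s'\le5).$$
The number $s_0=|z_0|$ maximizes $m(s)+k\log(R-s)$. If $s_0<2$, comparison with $s=3$ gives $N/20\le k\log4$, which is false for large $A$. So $s_0\ge2$, and comparison with $s=(s_0+R)/2$ gives
$$R-|z_0|\le40k/N.$$
For large $A$, Lemma 2 therefore applies to $E$. Its disc $\Delta$ has radius at most $40T/N$ and lies in the annulus of Lemma 1(b). Consequently
$$|V(z_0)|\ge e^{-CM^2},\qquad |V(z)/V(z_0)-1|\le 0.002\quad(z\in\Delta).$$

*Choosing $t$.* Choose $b$ with $|b|=|E(z_0)|$ and $b\nu<0$, and put $t=-b/V(z_0)$. By (2) and Cauchy's estimate, both $|b|$ and $|b\nu|=|E'(z_0)|$ are at most $\|E\|_8\le(40/41)^Ne^M$. Since $N\ge AM^2$, for large $A$ we get
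$$|b\nu|\le1,\qquad |t|\le\tfrac12,\qquad 2e^M|t|^2\le0.002|b|.$$
Now $|G(z,t)-E(z)-tV(z)|\le2e^M|t|^2$. So $G(\cdot,t)=E+w-b$ with $|w|\le|b|/250$ on $\Delta$.

Lemma 2 gives $K+1$ zeros of $G(\cdot,t)$ at which
$$|1+\partial_zG|\le1-|b\nu|+|b\nu|/5<1.$$
These are $K+1$ attracting fixed points, a contradiction. ∎

## 3. A polynomial bound on discs with small images

Fix $n$, and put
$$L=\max(2,\sup|Df|),\qquad S(z)=\max_{0\le j\le n}|Df^j(z)|\in[1,L^n].$$

**Proposition 4.** *For each $A>0$ there is $C=C(f,A)$ with the following property. Let $y$ have exact period $n$, let $\rho\ge e^{-An}$, and suppose $\rho S\le1/(10n)$ on $B(y,\rho)$. Then $B(y,\rho/40)$ contains at most $Cn^6$ fixed points of $f^n$.*

*Proof.* We may assume that $n$ is large. By (F), $y$ is then repelling.

*Step 1: coordinates.* The sphere has area $\pi$, and a ball of radius $n^{-1/2}$ has area less than $\pi/n$. After a rotation we may therefore assume that the orbit of $y$ is at distance at least $n^{-1/2}$ from $\infty$. For $z\in B(y,\rho)$ and $0\le j\le n$ we then have
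$$\sigma(f^jz,\infty)\ge\frac1{2\sqrt n},\qquad |f^jz|\le2\sqrt n.\tag{3}$$
On $B(y,\rho)$, the density $(1+|z|^2)^{-1}=\sin^2\sigma(z,\infty)$ is within a factor $2$ of its value at $y$. Put $\beta=\rho(1+|y|^2)/20$ and $\iota(\zeta)=y+\beta\zeta$. Then $\beta\ge e^{-Cn}$ and
$$B(y,\rho/40)\subset\iota(\mathbb D_1),\qquad \iota(\mathbb D_{10})\subset B(y,\rho).$$

*Step 2: a point without very close returns.* On $\mathbb D_{10}$ define
$$u_0=(f^n)'\circ\iota,\qquad u_j=(f^j\circ\iota-\iota)/\beta\quad(0<j<n).$$
By (3), $\|u_j\|_{10}\le e^{Cn}$ for all $j$. Also $|u_0(0)|\ge1$. We claim that $\|u_j\|_1\ge1/(10n)$ for $0<j<n$.

Suppose not, and let $g=\mathrm{id}+u_j=\iota^{-1}f^j\iota$. The points $\zeta_i=g^i(0)$, $0\le i\le n$, lie in $\overline{\mathbb D}_{1/10}$, where $|g'-1|\le1/(9n)$. The increments $\delta_i=\zeta_{i+1}-\zeta_i$ therefore satisfy $|\delta_i-\delta_{i-1}|\le|\delta_{i-1}|/(9n)$. It follows that
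$$|\delta_i-\delta_0|\le(e^{1/9}-1)|\delta_0|\le|\delta_0|/2\qquad(0\le i<n).$$
But $\sum_{i<n}\delta_i=g^n(0)=0$, so $\delta_0=0$. This says $f^j(y)=y$, contradicting the exact period. The claim follows.

Apply Lemma 1(a) to each $u_j$ and add. We obtain $\zeta_*$ on the unit circle with
$$\prod_{j=0}^{n-1}|u_j(\zeta_*)|\ge e^{-Cn^2}.\tag{4}$$

*Step 3: the perturbation.* Put $z_*=\iota(\zeta_*)$ and $\tau=e^{-n^2}$. For $|t|<1$ define
$$h(z)=\prod_{j=1}^{n-1}\big(z-f^j(z_*)\big),\qquad f_t(z)=f\big(z+\tau t\,h(z)\big).$$
For $z\in B(y,\rho)$ let $e_j=\sigma(f_t^jz,f^jz)$. If $j\le n$ and $e_j\le1/(4\sqrt n)$, then (3) gives $|f_t^jz|\le4\sqrt n$, and hence
$$e_{j+1}\le L\big(e_j+\tau(6\sqrt n)^n\big).$$
For large $n$ we have $nL^n\tau(6\sqrt n)^n\le1/(4\sqrt n)$. By induction, $|f_t^jz|\le4\sqrt n$ for all $j\le n$. Thus
$$G(\zeta,t)=\big(f_t^n(\iota\zeta)-\iota\zeta\big)/\beta$$
is holomorphic on $\mathbb D_{10}\times\mathbb D_1$ and bounded by $e^{Cn}$. Also $G(\cdot,0)\not\equiv0$, because $f^n\ne\mathrm{id}$.

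The chain rule gives
$$\partial_tf_t^n(z)\big|_{t=0}=\tau\sum_{j=0}^{n-1}(f^{n-j})'(f^jz)\,h(f^jz).$$
At $z=z_*$ only the term $j=0$ survives. By (4),
$$|\partial_tG(\zeta_*,0)|=\tau\beta^{n-2}\prod_{j=0}^{n-1}|u_j(\zeta_*)|\ge e^{-Cn^2}.$$

Each $f_t$ is rational, of degree between $d$ and $dn$. By (F), $f_t^n$ has at most $2dn^2$ attracting fixed points. Proposition 3, with $K=2dn^2$ and $M=Cn^2$, completes the proof. ∎

## 4. Proof of Theorem A

Let $\ell(z)$ be the distance from $z$ to the critical set of $f$. The following observation is from [P1].

**Lemma 5.** *For $x\in J$ and all sufficiently small $u>0$, at most $C(1+n/\log(1/u))$ times $j\in[0,n)$ satisfy $\ell(f^jx)\le u$.*

*Proof.* For small $u$ only critical points $a\in J$ matter. Suppose $z$ and $f^mz$ both lie in $\overline B(a,u)$, with $m\ge1$. On $\overline B(a,3u)$ we have $|Df^m|\le CuL^m$. If this bound were at most $1/4$, then $f^m$ would contract that ball into itself, contradicting $a\in J$. Hence $m\ge c\log(1/u)$. ∎

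It suffices to prove the bound of Theorem A for the set $Y$ of points of exact period $n$ in $B_n(x,r)$. Indeed, $B_n\subset B_m$ for $m\mid n$, and $\sum_{m\mid n}m^{10}\le2n^{10}$. Take $r_0\le1/2$ small. By monotonicity in $r$, we may also assume $r\ge r_0e^{-n}$.

We cover $Y$ by discs to which Proposition 4 applies, and count the discs by area, in the spirit of Gromov and Yomdin.

*Step 1: total area.* By the local normal form at critical points, $f$ is injective on $B(z,2r)$ whenever $\ell(z)>Cr$. By Lemma 5, each $f^j$ with $j\le n$ is therefore at most $v$-to-one on $B_n(x,2r)$, where
$$v=C\exp\big(Cn/\log(1/r)\big).$$
The image lies in a ball of radius $2Lr$. Integrating with respect to spherical area,
$$\int_{B_n(x,2r)}S^2\le\sum_{j=0}^n\int_{B_n(x,2r)}|Df^j|^2\le Cnvr^2.\tag{5}$$

*Step 2: area near each point.* Put $\eta=r/(5n\log_2L)\le1/(10n)$. For $y\in Y$ define $\rho(y)$ by
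$$\rho(y)\max_{\overline B(y,\rho(y))}S=\eta.$$
Then $e^{-Cn}\le\eta L^{-n}\le\rho(y)\le\eta$. We claim that
$$\int_{B(y,3\rho(y))\cap B_n(x,2r)}S^2\ge c\eta^2.\tag{6}$$

We use the point selection of Hofer's lemma. Choose $y_0\in\overline B(y,\rho(y))$ with $S(y_0)=\eta/\rho(y)$. Given $y_i$, let $B_i'=B(y_i,\eta/S(y_i))$. If $S\le2S(y_i)$ on $B_i'$, stop. Otherwise let $y_{i+1}\in B_i'$ be a point nearest to $y_i$ with $S(y_{i+1})=2S(y_i)$.

The process stops at an index $q\le n\log_2L$. The radii halve at each step, so $B_q'\subset B(y,3\rho(y))$. On the geodesic from $y_i$ to $y_{i+1}$ we have $S\le2S(y_i)$. Hence, for $z\in B_q'$ and $j\le n$,
$$\sigma(f^jz,f^jy)\le(2q+3)\eta\le r,$$
and so $B_q'\subset B_n(x,2r)$.

Choose $j$ with $|Df^j(y_q)|=S(y_q)$. The map $f^j$ sends $B_q'$ into a ball of radius $2\eta$. After rotations of the source and the target, the spherical and Euclidean metrics are uniformly comparable on both balls. The sub-mean-value inequality for $|(f^j)'|^2$ gives $\int_{B_q'}|Df^j|^2\ge c\eta^2$, proving (6).

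*Step 3: counting.* By Vitali's lemma there is $Y'\subset Y$ such that the balls $B(y,\rho(y)/120)$, $y\in Y'$, are disjoint, while the balls $B(y,\rho(y)/40)$, $y\in Y'$, cover $Y$.

Among the balls $B(y,3\rho(y))$ with $y\in Y'$, those with radius in a given dyadic range have bounded overlap. There are $O(n)$ such ranges. So (5) and (6) give
$$\#Y'\le Cn\cdot nvr^2/\eta^2\le Cn^4v.$$
By Proposition 4, $\#Y\le Cn^6\,\#Y'\le Cn^{10}v$. ∎

**Sharpness.** The map $s\mapsto-2\sin(\pi s/2)$ conjugates the tent map $T(s)=1-2|s|$ on $[-1,1]$ to $f(z)=z^2-2$ on $J$. For $m\ge2$, the interval $I=[-2^{1-m},2^{1-m}]$ contains disjoint intervals $I_+$ and $I_-=-I_+$, each mapped affinely onto $I$ by $T^m$. Their images under $T^j$, $1\le j\le m$, coincide and have length at most $|I|$. So for $m\mid n$, one Bowen ball of radius $2^{4-m}$ contains $2^{n/m}$ fixed points of $f^n$.

## 5. Proof of Theorem B

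For $t\ge0$, equality of the pressures already follows from Theorem A and [PRS]. We give a direct proof that yields (1). The separation of orbits that shadow critical orbits from those with a large univalent pull-back follows the idea of [PRS].

**Lemma 6.** *There is $c_0\in(0,1/4)$ with the following property. Let $m\le n$ and $s>0$, and suppose $0<s|Df^j(x)|\le c_0\ell(f^jx)/n$ for $0\le j<m$. Then for distinct $y,y'\in B(x,s)$ and $0\le j\le m$,*
$$\frac12\le\frac{\sigma(f^jy,f^jy')}{|Df^j(x)|\,\sigma(y,y')}\le2.$$

*Proof.* The map $f$ is univalent on $B(z,c\ell(z))$, with small image. By Koebe's theorem, for small $u/\ell(z)$ it multiplies distances in $B(z,u)$ by $|Df(z)|e^{O(u/\ell(z))}$. If the conclusion holds at time $j<m$, then $f^jB(x,s)\subset B(f^jx,2c_0\ell(f^jx)/n)$. The next step thus changes the logarithm of the ratio by at most $Cc_0/n$. Take $c_0$ small and induct. ∎

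### The upper bound

Every term of $Z_n(t)$ is at most $e^{nP(t)}$, as one sees from the invariant measure on the cycle. So we may assume that $n$ is large. Put $\varepsilon=e^{-\sqrt n}$. By Theorem A,
$$\#\big(\operatorname{Fix}(f^n)\cap B_n(x,\varepsilon)\big)\le e^{C\sqrt n}\qquad(x\in J).\tag{7}$$

Let $x\in\operatorname{Fix}(f^n)\cap J$, and let $(x_i)_{i\in\mathbb Z}$ be its periodic orbit, with $x_0=x$. Since $1\le|Df^n(x)|\le C\ell(x_i)L^n$, we have $\ell(x_i)\ge e^{-Cn}$. Define
$$a_i=\min_{k\ge0}\ \ell(x_{i-k})\,|Df^k(x_{i-k})|.$$
The minimum is attained with $k<n$, because $|Df^n(x)|\ge1$. Moreover
$$a_{i+1}=\min\big(\ell(x_{i+1}),\,|Df(x_i)|\,a_i\big).$$
Call $i$ *marked* if $a_i=\ell(x_i)$. If $k$ attains the minimum for $a_i$, then $i-k$ is marked. So every cycle contains a point of one of the following types:

* **I.** $a_i\le\varepsilon$ for all $i$, and $0$ is marked.
* **II.** $a_0>\varepsilon$ and $|Df^n(x)|\le100$.
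* **III.** $a_0>\varepsilon$ and $|Df^n(x)|>100$.

At the cost of a factor $n$, it suffices to sum over these points.

*Type I.* Using $O(n)$ dyadic shells, partition $\{\ell\ge e^{-Cn}\}$ into $O(n^3)$ cells $Q$ with $\operatorname{diam}Q<c_0\inf_Q\ell/n$. Code $x$ by its marked times in $[0,n)$ and the cells visited at those times. By Lemma 5 there are $O(\sqrt n)$ such times, so there are at most $e^{C\sqrt n\log n}$ codes.

If $i<i'$ are consecutive marked times of $x$, then
$$\ell(x_i)|Df^j(x_i)|=a_{i+j}\le\min(\ell(x_{i+j}),\varepsilon)\qquad(0\le j<i'-i).$$
Apply Lemma 6 at $x_i$ with $s=c_0\ell(x_i)/n$. It shows that every point with the same code as $x$ lies in $B_n(x,\varepsilon)$. By (7), there are at most $e^{C\sqrt n\log n}$ points of type I.

For the other two types put $\kappa=c_0\varepsilon/n$ and $s_x=\kappa/|Df^n(x)|$. Since $\varepsilon<a_n\le\ell(x_j)|Df^{n-j}(x_j)|$, we have
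$$s_x|Df^j(x)|\le c_0\ell(x_j)/n\qquad(0\le j<n).\tag{8}$$
So Lemma 6 applies on $B(x,s_x)$ with $m=n$.

*Type II.* Here $s_x\ge\kappa/100$. By (8) and Lemma 6, $B(x,\varepsilon\kappa/100)\subset B_n(x,\varepsilon)$. Partition the sphere into $e^{O(\sqrt n)}$ cells of diameter less than $\varepsilon\kappa/100$. By (7), there are at most $e^{C\sqrt n}$ points of type II.

*Type III.* Partition the sphere into $e^{O(\sqrt n)}$ cells of diameter at most $\kappa/10$. Fix a cell whose set $F$ of type III points is nonempty. Let $U$ be a closed ball of radius $\kappa/5$ centred in that cell.

For $x\in F$, Lemma 6 shows that $f^n$ maps $B(x,s_x)$ univalently onto a set containing $B(x,\kappa/2)\supset U$. The inverse branch $g_x$ fixes $x$ and has Lipschitz constant at most $1/50$, so $g_x(U)\subset U$. Distinct points $x$ give distinct branches of $f^{-n}$, because a contraction has only one fixed point. Hence the sets $g_x(U)$ are disjoint.

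These branches generate a compact subset of $J$ on which $f^n$ is the full shift on $F$. Let $\nu$ be the Bernoulli measure with weights $p_x$ proportional to $|Df^n(x)|^{-t}$, and let $\mu=\frac1n\sum_{j<n}f^j_*\nu$. Then $nh_\mu(f)=-\sum p_x\log p_x$. On $g_x(U)$, the derivative $|Df^n|$ is within a factor $2$ of $|Df^n(x)|$. Therefore
$$nP(t)\ge-\sum_{x\in F}p_x\log p_x-t\int\log|Df^n|\,d\nu\ge\log\sum_{x\in F}|Df^n(x)|^{-t}-|t|\log2.$$
Summing over the cells, and adding types I and II, proves (1).

### The lower bound

On an expanding repeller, the pressure of a Hölder potential is the upper growth rate of its periodic sums. So (P) gives $\limsup\frac1n\log Z_n(t)\ge P(t)$ for all real $t$.

It remains to bound the lower limit when $t\ge0$. Fix an expanding repeller $X\subset J$ and $\delta>0$. For $x\in X$ and $m\geq 1$, let $g$ be the branch of $f^{-m}$ sending $f^mx$ to $x$. For small $u>0$, independent of $x$ and $m$, the following hold:

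* $g$ is defined on $B(f^mx,u)$ and has uniformly bounded distortion;
* its image shrinks uniformly as $m\to\infty$;
* the first $m$ forward images of that image, and the image itself, have diameter less than $\delta/2$.

By topological exactness, choose $k$ with $f^kB(z,u/2)\supset J$ for all $z\in J$. Then choose $u'>0$ so that all components of $f^{-k}$ of any ball of radius $u'$ have diameter less than $u/2$.

Some component $W$ of $f^{-k}B(x,u')$ lies in $B(f^mx,u)$. For large $m$, the domain $g(W)$ is compactly contained in $B(x,u')$, and $f^{m+k}$ maps it properly onto that ball. By Rouché's theorem it contains a fixed point $x'$ of $f^{m+k}$, and
$$|Df^{m+k}(x')|\le C'|Df^m(x)|,$$
with $C'$ independent of $x$ and $m$. For large $m$ we have $x'\in J$, since $\sigma(x,x')\to0$ uniformly and only finitely many periodic points lie outside $J$.

The assignment $x\mapsto x'$ is injective on any $(m,\delta)$-separated set $F\subset X$. Thus
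$$Z_{m+k}(t)\ge (C')^{-t}\sum_{x\in F}|Df^m(x)|^{-t}.$$
Topological pressure can be computed with lower limits of the suprema of such sums [W, §9.1]. Let $m\to\infty$, then $\delta\to0$, and use (P). This gives $\liminf\frac1n\log Z_n(t)\ge P(t)$. ∎

## 6. Proof of Theorem C

*Step 1: a family.* There is a holomorphic family $f_t$, with $f_0=f$, such that the multiplier of the Cremer cycle has nonzero derivative at $t=0$, and $f_t$ has at most $K$ attracting cycles near that cycle. For $K=2d-2$ this follows from (L) and (F).

For polynomials we use Douady's perturbation $f_t=(\mathrm{id}+th)\circ f$. Here $h$ is a polynomial vanishing on the cycle, with $h'(z_0)=1$ and $h'=0$ at the other points of the cycle. The multiplier is multiplied by $1+t$. For small $t$, a restriction of $f_t$ to a large domain is polynomial-like with $K$ distinct critical values, so (F) applies.

Centre a local coordinate at the continuation of $z_0$ and reparametrize $t$. Then
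$$f_t^p(z)=\lambda z\exp(t+O(z)),\qquad|\lambda|=1.$$
Distinct cycles of $f_t^p$ near $0$ belong to distinct cycles of $f_t$. So at most $K$ of them are attracting.

*Step 2: the curve of cycles.* Suppose the theorem is false. There are finitely many cycles of each period. So along a sequence $n\to\infty$ there are $c_n\to0$ and $K+1$ cycles of $f^p$, of exact period $n$, meeting $\{|z|<c_n^2/n\}$. All $o(1)$ terms below are uniform along this sequence.

Rescale by $z=c_nu/n$ and $t=s/n$, and write $\gamma_s(u)$ for the rescaled map $f_t^p$. For $|u|<4$, $|s|<2$ and $j\le n$, induction gives
$$\gamma_s^j(u)=\lambda^ju\exp\big(js/n+O(c_nj/n)\big).\tag{9}$$
Since $\gamma_0^n$ has a nonzero fixed point in $\mathbb D_4$, we get $\lambda^n\to1$. Therefore
$$\gamma_s^n(u)=u\exp(s+e(u,s)),$$
where $e$ is holomorphic and $e=o(1)$.

By Rouché's theorem, $s+e(u,s)=0$ has exactly one solution $s=\psi(u)$ in $\mathbb D_1$. The function $\psi$ is holomorphic and $o(1)$. For $0<|u|<4$ and $|s|<1$,
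$$\gamma_s^n(u)=u\iff s=\psi(u).\tag{10}$$

Put $\alpha(u)=\gamma_{\psi(u)}(u)$. For $0<|u|<3$, the $\gamma_{\psi(u)}$-orbit of $u$ is periodic and lies in $\mathbb D_4\setminus\{0\}$ by (9). By (10), $\psi$ is constant on this orbit. Thus, on $\mathbb D_3$,
$$\psi\circ\alpha=\psi,\qquad\alpha^n=\mathrm{id},\qquad \alpha^j(u)=\gamma_{\psi(u)}^j(u)=\lambda^ju(1+o(1))\quad(j\le n).$$

Let $\omega=\alpha'(0)$ and $\phi=\frac1n\sum_{j<n}\omega^{-j}\alpha^j$. Then $\phi(u)=u(1+o(1))$. So $\phi$ is univalent on $\mathbb D_2$, with image containing $\mathbb D_{3/2}$. On $\mathbb D_2$ it satisfies $\phi\circ\alpha=\omega\phi$. The given cycles have exact period $n$, so $\omega$ is a primitive $n$-th root of unity. Consequently
$$\psi(u)=\Psi\big(\phi(u)^n\big)$$
for a function $\Psi$ holomorphic near $\overline{\mathbb D}_1$. It is not identically zero, since $f^{np}\ne\mathrm{id}$.

Each $v\in\mathbb D_1\setminus\{0\}$ labels one cycle $\{\phi(u)^n=v\}$ of $\gamma_{\Psi(v)}$. The given cycles yield $K+1$ distinct zeros of $\Psi$, all tending to $0$.

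*Step 3: multipliers.* Differentiate $\psi+e(u,\psi)=0$. The multiplier of the cycle labelled $v$ is
$$1+u\,\partial_ue=1-(1+\partial_se)\,u\psi'(u)=1-(1+o(1))\,nv\Psi'(v).$$
Here $nv\Psi'(v)=o(1)$, because $\psi'=o(1)$. So for large $n$ the cycle is attracting whenever $v\Psi'(v)$ lies in the sector $\Gamma=\{w\ne0:|\arg w|<\pi/4\}$. By Step 1,
$$\#\{v\in\mathbb D_1:\Psi(v)=b,\ v\Psi'(v)\in\Gamma\}\le K\quad\text{for every }b\in\mathbb C.\tag{11}$$
This property is unchanged if $\Psi$ is multiplied by a positive number.

*Step 4: contradiction.* Let $v_0$ maximize $|\Psi(v)|(1-|v|)^k$ on $\overline{\mathbb D}_1$, with $k$ as in Lemma 2.

Suppose $|v_0|\ge1/2$. Apply Lemma 2 with $b=|\Psi(v_0)|$ and $w=0$. It gives $K+1$ solutions of $\Psi(v)=b$ with $|\Psi'(v)/(b\nu)-1|<1/5$ and $|v/v_0-1|\le T/k$. Since $\nu v_0>0$, they all satisfy $v\Psi'(v)\in\Gamma$. This contradicts (11).

So $|v_0|<1/2$ for all large $n$ in our sequence. The functions $\Psi/|\Psi(v_0)|$ are bounded in modulus by $(1-|v|)^{-k}$. A subsequence therefore converges locally uniformly to some $\Psi_\infty\not\equiv0$. This limit has a zero of order $m\ge K+1$ at $0$.

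For small $b>0$, the equation $\Psi_\infty(v)=b$ has $m$ simple solutions near $0$. At each of them $v\Psi_\infty'(v)/b$ is close to $m$, so $v\Psi_\infty'(v)\in\Gamma$. By Hurwitz's theorem, (11) again fails for large $n$. ∎

**Sharpness.** We adapt Cremer's classical example. Let $f(z)=\lambda z+z^d$. For Baire-generic $\lambda$ on the unit circle, $0<|\lambda^n-1|<e^{-nd^n}$ for infinitely many primes $n$. The product of the nonzero roots of $f^n(z)-z$ has modulus $|\lambda^n-1|$, so one root has modulus less than $e^{-n}$. For large such $n$ this root has exact period $n$, and in particular $0$ is a Cremer point.

The map $f$ commutes with multiplication by the $(d-1)$-th roots of unity. The stabilizer of the cycle in this group acts freely on its $n$ points, so its order divides both $n$ and $d-1$. It is therefore trivial, and $d-1$ distinct cycles of period $n$ meet $\{|z|<e^{-n}\}$.
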